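\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\ext{\operatorname{ext}}
\newcommand\Perf{\operatorname{Perf}}
\newcommand\Stab{\operatorname{Stab}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ch{\operatorname{ch}}
\newcommand\To{\longrightarrow}
\newcommand\barA{\mathsf{B}A}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
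\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem*{conv}{Conventions}

\begin{document}

\title{Equivalences of K3 categories preserve orientation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Szendr\H{o}i's orientation conjecture for every K3 category that has a stability condition with the expected stable objects. This includes the Kuznetsov components of all cubic fourfolds and of all even-dimensional Gushel--Mukai varieties. We deduce it from a stronger statement: the central charge of any stability condition on such a category, in any component of the stability manifold, lies in Bridgeland's domain $\cP_0^+$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Sze}, Szendr\H{o}i used mirror symmetry to predict that a derived equivalence of K3 surfaces must preserve the orientation of the four positive directions in the Mukai lattice. This was proved by Huybrechts, Macr\`i and Stellari \cite{HMS2}, and extended to twisted K3 surfaces by Reinecke \cite{Rei}. The prediction also makes sense for \emph{K3 categories}, such as the Kuznetsov component of a cubic fourfold, and it is part of the expected description of their equivalences. See \cite{Huy, MS} for this circle of questions.

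The orientation can be read off from Bridgeland stability conditions. Let $\cT$ be a K3 category, and let $\cP_0$ be the set of central charges whose kernel is negative definite and contains no $(-2)$-class. This set splits into two halves $\cP_0^\pm$, one for each orientation. For a K3 surface, Bridgeland \cite{Br2} found one component of $\Stab(\cT)$ and showed that it covers $\cP_0^+$. An equivalence reversing the orientation would carry it to a component over $\cP_0^-$. So the conjecture follows if we can control the central charges on all the other components, whose existence has not been ruled out.

That is what we do here. We assume that $\cT$ has one stability condition for which every primitive class of square at least $-2$ contains a stable object. We then show that \emph{every} stability condition has its central charge in $\cP_0^+$, so that there is a covering map
$$\Stab(\cT)\To \cP_0^+$$
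defined on the whole stability manifold (Theorem \ref{thm.main}). It follows that all equivalences between such categories preserve orientation (Corollary \ref{cor.main}). The definitions and examples are in Section \ref{sect.K3}.

For twisted K3 surfaces the corollary recovers \cite{HMS2, Rei}, which we do not use. Those results also cover the autoequivalences of any Kuznetsov component that is equivalent to a twisted K3 surface, and one could try to reach further cases by deforming Fourier--Mukai kernels, as in \cite{AT, Huy}. Our argument needs no link between $\cT$ and a surface. The theorem on stability conditions is, as far as we know, new even for K3 surfaces.

As in \cite{HMS2}, the plan is to pass to the generic fibre of a formal deformation, where there are fewer objects. We deform in a non-commutative direction, and in Section \ref{sect.deform} we arrange that the only surviving classes are those in a chosen sublattice $\Lambda$. In Section \ref{sect.hearts} we show that any noetherian heart in $\cT$ can be used to break up objects of the generic fibre. In Section \ref{sect.charges} we apply this twice. Taking $\Lambda$ of rank one shows that the central charge lies in $\cP_0$, and taking $\Lambda$ to be a positive definite plane determines the orientation.

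We do not show that $\Stab(\cT)$ is connected, and we say nothing about K3 categories on which no stability condition is known.

\begin{conv}
We work over $\C$, and functors are exact and $\C$-linear. We write $R=\C[[t]]$ and $K=\C((t))$, and a subscript $0$ on an object denotes its reduction modulo $t$. Stability conditions are numerical, and have the support property with respect to the full numerical Grothendieck group.
\end{conv}

\section{K3 categories}\label{sect.K3}

Let $X$ be a smooth projective variety and let $\cT\subset D^b(X)$ be an admissible subcategory. Then $\cT=\Perf(A)$ for a smooth and proper dga $A$. Let $N$ be the image of $K_0(\cT)$ in $H^*(X,\Q)$, and write $v(E)\in N$ for the class of an object. The Mukai pairing on $N$ is $(v,w)=-\chi(v,w)$.

\begin{defn}\label{defn.K3}
We call $\cT$ a \emph{K3 category} if:
\begin{enumerate}
\item[(i)] its Serre functor is $[2]$, in the sense that $A^*\cong A[2]$ as bimodules;
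\item[(ii)] its Hochschild homology vanishes in odd degrees;
\item[(iii)] the Mukai pairing on $N$ is non-degenerate, of signature $(2,\rho)$ for some $\rho\geq 0$.
\end{enumerate}
\end{defn}

By (iii), $N$ is the numerical Grothendieck group of $\cT$. By (i) we have $HH^i(\cT)\cong HH_{i-2}(\cT)^*$. In particular $HH^3(\cT)=0$, and the unit of $HH^0(\cT)$ gives a functional on $HH_{-2}(\cT)$ which induces the Serre traces
$$\tr:\Ext^2(E,E)\to \C.$$
A class $\beta\in HH^2(\cT)$ has a component $\beta_E\in \Ext^2(E,E)$ at each object, and $\tr(\beta_E)$ is the pairing of $\beta$ with $\ch(E)\in HH_0(\cT)$.

The groups $HP_0(\cT)$ and $HH_0(\cT)$ are summands of $H^{even}(X,\C)$ and $\bigoplus H^{p,p}(X)$ respectively, compatibly with Chern characters (see \cite{Wei}). So we have the following two facts, which are all that we need from $X$.
\begin{enumerate}
\item[(A)] The Chern character $K_0(\cT)\to HP_0(\cT)$ factors through $N$.
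\item[(B)] The Chern character embeds $N\otimes \C$ in $HH_0(\cT)$. Hence the functions $E\mapsto \tr(\beta_E)$, for $\beta\in HH^2(\cT)$, are exactly the homomorphisms $N\to\C$.
\end{enumerate}

Let $\cP\subset \Hom(N,\C)$ be the set of $Z$ whose kernel in $N_\R$ is negative definite. Let $\cP_0\subset \cP$ be the subset where $Z(\delta)\neq 0$ for all $\delta\in N$ with $\delta^2=-2$. If we fix a positive definite plane in $N_\R$, then a point of $\cP$ amounts to a maximal negative definite subspace together with an isomorphism from our plane to $\C$. So $\cP$ has two components, distinguished by the orientation that $Z$ induces on the plane.

We will use Bridgeland's theorem \cite{Br1} that the map $\Stab(\cT)\to \Hom(N,\C)$ is a local homeomorphism.

\begin{defn}
A stability condition $\sigma$ \emph{has enough objects} if every primitive $v\in N$ with $v^2\geq -2$ is the class of a $\sigma$-stable object.
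\end{defn}

\subsection{Three examples}\label{sect.examples}

In each example $\cT$ has a Mukai lattice of signature $(4,20)$, with a Hodge structure of K3 type, and $N$ is its lattice of Hodge classes. There is a distinguished component $\Stab^\dagger(\cT)$, and the cited theorem says the following: if $v$ is primitive with $v^2\geq -2$, and $\sigma\in\Stab^\dagger(\cT)$ avoids a locally finite set of walls depending on $v$, then there is a $\sigma$-stable object of class $v$. Since $N$ is countable, a very general $\sigma\in \Stab^\dagger(\cT)$ has enough objects.

\begin{eg}
Let $\cT=D^b(S,\alpha)$, for a projective K3 surface $S$ with a Brauer class $\alpha$. This is admissible in the derived category of a Severi--Brauer variety over $S$. Stability conditions were constructed in \cite{Br2, HMS1}. The existence of stable objects rests on work of Mukai and Yoshioka, and is \cite[Theorem 2.15]{BM}.
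\end{eg}

\begin{eg}
Let $X$ be a smooth cubic fourfold, and let $\cT=\langle \cO,\cO(1),\cO(2)\rangle^\perp$ be its Kuznetsov component \cite{Kuz, AT}. Stability conditions were constructed in \cite{BLMS}, and the existence of stable objects is \cite[Theorem 29.2]{BLMNPS}.
\end{eg}

\begin{eg}
Let $\cT$ be the Kuznetsov component of a smooth Gushel--Mukai fourfold or sixfold \cite{KP}. Stability conditions were constructed in \cite{PPZ}, and the existence of stable objects is \cite[Theorem 1.5]{PPZ}.
\end{eg}

For the rest of the paper $\cT=\Perf(A)$ is a K3 category.

\section{Formal deformations}\label{sect.deform}

A generator of $\cT$ will usually be obstructed in the directions that interest us, so we must allow curved deformations of $A$ (compare \cite{LV, Pos}). We set up what we need by hand.

\subsection{Curved modules}

Let $\barA=\bigoplus_{k\geq 0}A[1]^{\otimes k}$ be the bar coalgebra, with its differential $b$. Its coderivations are the Hochschild cochains of $A$. By a \emph{deformation} we mean an $R$-linear coderivation
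$$b_t=b+tb_1+t^2b_2+\cdots$$
of $\barA[[t]]$, of degree one, with $b_t^2=0$. Since $HH^3(\cT)=0$, any solution to this equation modulo $t^{n+1}$ extends to a deformation. In particular, given a deformation $b_t$, a Hochschild 2-cocycle $\beta$ and an integer $n\geq 1$, there is a deformation congruent to $b_t+t^n\beta$ modulo $t^{n+1}$.

Fix a deformation. A \emph{curved module} $E$ is a graded vector space $M$, with a degree one $R$-linear coderivation $D$ of the comodule $(M\otimes \barA)[[t]]$ compatible with $b_t$. We require that $D$ reduces modulo $t$ to a cohomologically unital $A_\infty$-module $E_0$ over $A$. Thus the \emph{curvature}
$$h_E=D^2$$
is a comodule map, and is divisible by $t$. The coderivation $D$ is freely determined by its component $M\otimes \barA\to M[[t]]$, so every such $A_\infty$-module is the reduction of a curved module.

Morphisms of curved modules are $R$-linear comodule maps, so
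$$\Hom^\bullet(E,E')=\Hom^\bullet(M\otimes \barA,\,M')[[t]],$$
with `differential' $d=[D,-]$. Let $\cC$ be the curved dg-category of those $E$ for which $E_0$ is perfect. (To make it essentially small, we only allow $M$ of cardinality at most that of $\C$.) Its reduction $\cC_0$ is a dg-enhancement of $\cT$.

The objects of $\cC$ with zero curvature form a pre-triangulated dg-category over $R$, whose homotopy category we call $\cT_R$. Tensoring its morphisms with $K$ gives a triangulated category $\cT_K$, the \emph{generic fibre}. For $E,F\in \cT_R$ we put
$$v(E)=v(E_0), \qquad \ext^i_K(E,F)=\dim_K\Hom_{\cT_K}(E,F[i]).$$

By the homological perturbation lemma, $\Hom^\bullet(E,F)$ is homotopy equivalent to the finite free module $\Ext^\bullet(E_0,F_0)\otimes R$, with a differential divisible by $t$. Hence:
\begin{equation}\label{eq.semi}
\ext^i_K(E,F)\leq \dim \Ext^i(E_0,F_0),\qquad \sum_i(-1)^i\ext^i_K(E,F)=-\big(v(E),v(F)\big).
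\end{equation}
It also follows that $E\cong 0$ whenever $E_0\cong 0$.

\subsection{The trace}

Let $C$ be the normalized Hochschild complex of $\cC$, formed using direct sums and tensor products over $\C$. Its differential $\partial$ has three terms, which compose two entries, apply $d$ to an entry, or insert a curvature. Together with the Connes operator $B$ it is a mixed complex \cite{GJ}. Let $u$ be a variable of degree $2$. We have the periodic and cyclic complexes
$$C((u))\qquad\mbox{and}\qquad CC=C((u))/C[[u]],$$
both with differential $\partial+uB$.

Consider the functionals $CC\to R$ that are $R$-linear in each entry. They form a complex whose underlying graded module is $V[[t]]$, and whose reduction $V$ is the cyclic cochain complex of $\cC_0$. Since $HH_\bullet(\cT)$ is even, $HC_\bullet(\cT)$ is even too, and $HH_\bullet(\cT)\to HC_\bullet(\cT)$ is injective. So the Serre trace is represented by a degree zero cocycle in $V$, and we can lift this order by order because $H^1(V)=0$. We obtain a cocycle
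$$\theta: CC\to R$$
such that $\theta(u^{-1}f)\equiv\tr(f_0)$ modulo $t$, for any degree $2$ endomorphism $f$ whose reduction $f_0$ is closed.

\begin{lem}\label{lem.serre}
For any $E\in \cT_R$ we have $\ext^2_K(E,E)=\ext^0_K(E,E)$.
\end{lem}
\begin{proof}
Since $h_E=0$, the pairing $(f,g)\mapsto \theta(u^{-1}fg)$ is a chain map from $\End^\bullet(E)^{\otimes 2}$ to $R[-2]$. Modulo $t$ it is the Serre pairing, which is perfect. As $\End^\bullet(E)$ is a perfect complex over $R$, the pairing is perfect over $R$.
\end{proof}

Now let $E\in \cC$ and suppose that $h_E$ is divisible by $t^n$, where $n\geq 1$. The reduction of $h_E/t^n$ is closed, so it defines an obstruction class:
$$o_n(E)\in \Ext^2(E_0,E_0).$$
Adding $t^n\phi$ to $D$ changes $h_E$ by $t^nd\phi$ modulo $t^{n+1}$. So if $o_n(E)=0$ then we can make $h_E$ divisible by $t^{n+1}$, without changing $D$ modulo $t^n$.

The next lemma says that the trace of the obstruction depends only on the class of $E_0$. It is a form of semiregularity, and the idea of deducing such statements from Goodwillie's theorem is due to Pridham \cite{Pri}.

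\begin{lem}\label{lem.obs}
Let $E^1,\dots,E^k\in \cC$ have curvatures divisible by $t^n$. If $\sum m_i\, v(E^i_0)=0$ for some integers $m_i$, then $\sum m_i\tr o_n(E^i)=0$.
\end{lem}
\begin{proof}
Let $F^wC$ be spanned by the tensors whose entries vanish to total order at least $w$ in $t$. This is a filtration by mixed complexes. Inserting a curvature raises the order, so the associated graded is the Hochschild mixed complex of the dg-category $\cC_0\otimes \C[t]$, graded by weight in $t$. The derivation $t\partial_t$ acts as zero on periodic cyclic homology \cite{Goo}, so the pieces of positive weight have acyclic periodic complexes. Therefore
\begin{equation}\label{eq.good}
(C/F^{n+1}C)((u))\To (C/F^1C)((u))
\end{equation}
is a quasi-isomorphism, and its target computes $HP_\bullet(\cT)$.

Let $E$ be one of the $E^i$. Then $B(1_E)=0$ and $\partial(1_E)=\pm 1_E\otimes h_E=\pm B(h_E)$, while $\partial(h_E)=\pm h_E\otimes h_E$ lies in $F^{2n}C\subset F^{n+1}C$. So, for a sign that does not depend on $E$, the element
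$$c(E)=1_E\mp u^{-1}h_E$$
is a cycle in the source of \eqref{eq.good}. Its image is the Chern character of $E_0$. By fact (A), $\sum m_i\,c(E^i)$ is a boundary.

Project it to $CC$, which kills the terms $1_{E^i}$, and apply $\theta$, which sends $F^{n+1}$ into $t^{n+1}R$. We get
$$\sum m_i\,\theta(u^{-1}h_{E^i})\equiv 0 \mod t^{n+1},$$
and the coefficient of $t^n$ on the left is $\sum m_i \tr o_n(E^i)$.
\end{proof}

\subsection{Choosing the direction}

\begin{prop}\label{prop.deform}
Let $\Lambda\subset N$ be a primitive sublattice. Let $F^1,\dots,F^k\in \cT$ be objects with $\Hom(F^i,F^i)=\C$ and $v(F^i)\in \Lambda$. Then there is a deformation such that:
\begin{enumerate}
\item[(i)] each $F^i$ is the reduction of an object of $\cT_R$;
\item[(ii)] every object of $\cT_R$ has its class in $\Lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose we change $b_t$ by $t^n\beta$ modulo $t^{n+1}$, and keep the component $M\otimes \barA\to M[[t]]$ of a curved module $E$ fixed. Then $h_E$ changes, modulo $t^{n+1}$, by $t^n$ times the cocycle obtained by inserting $\beta$ into the structure maps of $E_0$. Up to a universal sign this cocycle represents $\beta_{E_0}$. In particular, comparing $b_t$ with the trivial deformation gives $o_1(E)=\pm(b_1)_{E_0}$.

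Choose a homomorphism $N\to \C$ whose kernel is exactly $\Lambda$. By fact (B) it comes from a Hochschild cocycle, and we start with a deformation having this cocycle as $b_1$. Then $\tr o_1(E)=0$ if and only if $v(E_0)\in \Lambda$. This gives (ii), and we will not change $b_1$ again.

Lift each $F^i$ to a curved module $E^i$. By Serre duality the trace is an isomorphism on $\Ext^2(F^i,F^i)$, so $o_1(E^i)=0$ and we can make all the curvatures divisible by $t^2$.

Suppose they are divisible by $t^n$, with $n\geq 2$. By Lemma \ref{lem.obs} the assignment $v(F^i)\mapsto \tr o_n(E^i)$ extends to a homomorphism $N\to\C$. By fact (B) there is a cocycle $\beta$ with $\beta_{F^i}=o_n(E^i)$ for all $i$. Changing $b_t$ by $\mp t^n\beta$ and higher order terms, we make all the $o_n(E^i)$ vanish. We can then make the curvatures divisible by $t^{n+1}$. This step changes nothing modulo $t^n$, so the process converges and gives (i).
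\end{proof}

\section{Hearts and the generic fibre}\label{sect.hearts}

In this section we fix any deformation. The method is Langton's algorithm \cite{Lan}, which was adapted to noetherian hearts by Abramovich and Polishchuk \cite{AP}; see also \cite{BLMNPS}. Deformations of t-structures and stability conditions have also been studied by Li, Macr\`i, Perry, Stellari and Zhao. We give a direct argument, which needs a heart only on the special fibre.

First we need elementary modifications.

\begin{lem}\label{lem.modify}
Let $E\in\cT_R$, and let $S\to E_0\to Q$ be an exact triangle in $\cT$. Then there is a morphism $\pi:E'\to E$ in $\cT_R$ which is invertible in $\cT_K$, and an exact triangle
$$Q\To E'_0\To S,$$
such that $\pi_0$ is the composite $E_0'\to S\to E_0$.
\end{lem}
\begin{proof}
Lift $S$ to a curved module $\tilde S$, and lift a closed representative of $S\to E_0$ to a morphism $j:\tilde S\to E$. Write $h_{\tilde S}=tc$ and $Dj-jD=te$. Then $Dc=cD$ and $De+eD=-jc$. Put $E'=\tilde S\oplus E\oplus \tilde S[1]$, with:
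$$D'(x,y,z)=\big(Dx+tz,\;\; Dy+ex-jz,\;\; -Dz-cx\big).$$
The relations above say that $D'^2=0$, and that $\pi(x,y,z)=jx+ty$ is closed. Modulo $t$, the last two summands form a submodule isomorphic to $Q$, the quotient is $S$, and $\pi_0$ is as stated.

Let $\iota:E\to E'$ be the inclusion of the middle summand. Its cone is isomorphic to the quotient $\tilde S\oplus \tilde S[1]$, on which $(x,z)\mapsto (0,x)$ is a null-homotopy of $t$. So $\iota$ is invertible in $\cT_K$. Since $\pi\iota=t$, the same is true of $\pi$.
\end{proof}

Now let $\cA\subset \cT$ be the heart of a bounded t-structure, and assume that $\cA$ is noetherian.

\begin{lem}\label{lem.langton}
Let $E\in \cT_R$ with $E_0\in \cT^{[a,0]}$, where $a<0$. Then there is an exact triangle
$$G\To E'\To H$$
in $\cT_R$ with $G_0\in \cT^{[a,-1]}$ and $H_0\in \cA$, such that $v(E')=v(E)$ and $E'\cong E$ in $\cT_K$.
\end{lem}
\begin{proof}
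Set $E^{(0)}=E$. Given $E^{(n)}$, let $S^{(n)}$ be the truncation of $E_0^{(n)}$ in negative degrees, and let $Q^{(n)}\in\cA$ be its zeroth cohomology. Lemma \ref{lem.modify} produces $E^{(n+1)}\to E^{(n)}$ and a triangle:
$$Q^{(n)}\To E_0^{(n+1)}\To S^{(n)}.$$
So $E_0^{(n+1)}$ lies in $\cT^{[a,0]}$, it has the same class as $E_0$, and $Q^{(n)}\to Q^{(n+1)}$ is surjective. Since $\cA$ is noetherian, these surjections are isomorphisms for all $n\geq m$, say. For such $n$, the long exact sequence shows that the composite $S^{(n+1)}\to E_0^{(n+1)}\to S^{(n)}$ is an isomorphism too.

Put $E'=E^{(m)}$, and let $G$ be the homotopy limit of the tower $(E^{(n)})_{n\geq m}$. Explicitly, $G$ is the shifted cone on the endomorphism $1-\pi$ of $\prod_{n\geq m} E^{(n)}$, where the product is formed on the underlying graded vector spaces. It has zero curvature, and $G_0$ is the homotopy limit of the $E_0^{(n)}$ in the derived category of $A$.

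The transition maps in this reduced tower factor through the $S^{(n)}$, so the tower is pro-isomorphic to the constant tower $S^{(m)}$. Hence $G_0\to E'_0$ is isomorphic to $S^{(m)}\to E'_0$. In particular $G_0$ is perfect, so $G\in \cT_R$. The cone $H$ on $G\to E'$ has $H_0\cong Q^{(m)}$.
\end{proof}

The inequality in the next statement goes back to Mukai \cite{Muk}, and is used in a similar way in \cite{HMS1, BB}.

\begin{prop}\label{prop.pieces}
For any $E\in \cT_R$ there are objects $H^1,\dots,H^r\in \cT_R$, each reducing to a shift of a non-zero object of $\cA$, such that $E$ is an iterated extension of the $H^i$ in $\cT_K$, each occurring once, and:
$$\sum_i v(H^i)=v(E),\qquad \sum_i \ext^1_K(H^i,H^i)\leq \ext^1_K(E,E).$$
\end{prop}
\begin{proof}
We use induction on the amplitude of $E_0$. If $E_0$ is zero or lies in a shift of $\cA$ then there is nothing to do. Otherwise, shift $E$ and apply Lemma \ref{lem.langton}. We have $\Hom(G_0,H_0)=0$, so also $\Ext^2(H_0,G_0)=0$ by Serre duality. By \eqref{eq.semi},
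$$\ext^0_K(G,H)=\ext^2_K(H,G)=0.$$

Over $K$, the complex $\End^\bullet(E')$ is quasi-isomorphic to one with a three-step filtration, whose graded pieces are:
$$\Hom^\bullet(G,H),\qquad \End^\bullet(G)\oplus \End^\bullet(H),\qquad \Hom^\bullet(H,G).$$
In the spectral sequence, the degree one part of the middle term can only receive a differential from $\Ext^0(G,H)$, and can only send one to $\Ext^2(H,G)$. So it survives, and:
$$\ext^1_K(G,G)+\ext^1_K(H,H)\leq \ext^1_K(E,E).$$
Now apply the inductive hypothesis to $G$, and discard $H$ if it is zero.
\end{proof}

\section{Central charges}\label{sect.charges}

From now on we assume that $\cT$ has a stability condition $\sigma$ with enough objects. A $\sigma$-stable object $F$ has $\Hom(F,F)=\C$ and no negative self-Exts, so $\Ext^1(F,F)$ has dimension $v(F)^2+2$.

Let $\tau=(Z,P)$ be any stability condition on $\cT$. We call $\tau$ \emph{rational} if $Z(N)\subset \Q[i]$. Let $\Theta\subset \R$ be the dense set of those $\phi$ for which the ray $\R_{>0}e^{i\pi\phi}$ meets $\Q[i]$. If $\tau$ is rational and $\phi\in \Theta$ then the image of $\operatorname{Im}(e^{-i\pi\phi}Z)$ is discrete, so the heart
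$$\cA_\phi=P(\phi,\phi+1]$$
is noetherian \cite[Proposition 5.0.1]{AP}. Of course $Z$ does not vanish on any non-zero object of $\cA_\phi$.

\subsection{One class at a time}

\begin{prop}\label{prop.P0}
The central charge of every stability condition on $\cT$ lies in $\cP_0$.
\end{prop}
\begin{proof}
Suppose first that $\tau$ is rational, and let $v$ be a primitive class with $v^2\geq -2$. Apply Proposition \ref{prop.deform} to $\Lambda=\Z v$ and a $\sigma$-stable object of class $v$. We get $E\in \cT_R$ with $v(E)=v$. Apply Proposition \ref{prop.pieces} to $E$ and the heart $\cA_0$. Since $v\neq 0$ we have $r\geq 1$. The class $v(H^1)$ is a multiple of $v$, and $Z$ does not vanish on it. So $Z(v)\neq 0$.

Now let $\tau$ be arbitrary, and suppose $Z\notin \cP_0$. Then $Z$ kills either a $(-2)$-class, or a non-zero real vector $x$ with $x^2\geq 0$. In the second case $x$ is a limit of rational vectors of positive square. So in both cases there are charges $Z':N\to \Q[i]$, arbitrarily close to $Z$, which kill some primitive class of square at least $-2$. By Bridgeland's theorem, such a $Z'$ close enough to $Z$ is the central charge of a rational stability condition. This contradicts the first paragraph.
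\end{proof}

In particular the central charge $Z_\sigma$ lies in $\cP$. We write $\cP^+$ for the component containing it, and $\cP_0^+=\cP^+\cap\cP_0$. In the examples of Section \ref{sect.examples} this is the usual choice.

\subsection{A positive plane}

Fix a primitive positive definite sublattice $\Lambda\subset N$ of rank two. Let us call a non-zero vector $v\in \Lambda$ \emph{short} if it has the smallest square in its coset $v+2\Lambda$. These are the classical Voronoi vectors of $\Lambda$.

\begin{lem}\label{lem.lattice}
For either orientation of $\Lambda_\R$ there are primitive short vectors
$$v_0,\;v_1,\;\dots,\;v_k=-v_0$$
which make one half-turn, moving strictly anticlockwise, and satisfy $(v_i,v_{i+1})>0$ for all $i$.
\end{lem}
\begin{proof}
Take a reduced basis $e,f$ of $\Lambda$, so that $p=(e,f)$ satisfies $0\leq 2p\leq e^2\leq f^2$. Then:
$$(xe+yf)^2=(e^2-p)x^2+(f^2-p)y^2+p(x+y)^2.$$
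The three coefficients are non-negative, so $e$, $f$ and $f-e$ are short. If $p=0$ then $e+f$ is short as well. Use the sequence $e,\,f,\,f-e,\,-e$ if $p>0$, and the sequence $e,\,e+f,\,f,\,f-e,\,-e$ if $p=0$. For the other orientation, reverse the sequence.
\end{proof}

On the generic fibre, a lift of a $\sigma$-stable object with short class has a well-defined phase with respect to $\tau$, even if its reduction is far from being $\tau$-semistable.

\begin{lem}\label{lem.phase}
Let $\tau$ be rational, and fix a deformation for which all objects of $\cT_R$ have their class in $\Lambda$. To each $E\in \cT_R$ such that $E_0$ is $\sigma$-stable and $v(E)$ is short, we can assign a real number $\psi(E)$ such that:
\begin{enumerate}
\item[(i)] $Z(v(E))\in \R_{>0}\,e^{i\pi\psi(E)}$ and $\psi(E[1])=\psi(E)+1$;
\item[(ii)] if $\ext^0_K(E,E')\neq 0$ then $\psi(E)\leq \psi(E')$.
\end{enumerate}
\end{lem}
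\begin{proof}
Let $\phi\in \Theta$, and apply Proposition \ref{prop.pieces} to $E$ and $\cA_\phi$. Write $v=v(E)$ and $w_i=v(H^i)$. Each $w_i$ lies in $\Lambda$ and has $Z(w_i)\neq 0$, so $w_i^2>0$, and $H^i$ is non-zero in $\cT_K$ by \eqref{eq.semi}. The self-Exts of $H^i_0$ lie in degrees $0,1,2$. So \eqref{eq.semi} and Lemma \ref{lem.serre} give:
$$\ext^1_K(H^i,H^i)=w_i^2+2\ext^0_K(H^i,H^i)\geq w_i^2+2.$$
Since $\ext^1_K(E,E)\leq v^2+2$, we deduce that:
$$\sum_{i=1}^r w_i^2+2r\leq v^2+2.$$
On the other hand $\sum w_i^2$ is the average of $(\pm w_1\pm\dots\pm w_r)^2$ over all choices of signs. Each of these signed sums lies in $v+2\Lambda$, and $v$ is short, so $\sum w_i^2\geq v^2$. Hence $r=1$.

Thus $E$ is isomorphic in $\cT_K$ to an object $H$ of class $v$ with $H_0\in P(\alpha,\alpha+1]$, for some $\alpha\in \phi+\Z$. Let $\psi$ be the unique number in $(\alpha,\alpha+1]$ with $Z(v)\in \R_{>0}e^{i\pi\psi}$.

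Suppose other choices, including that of $\phi$, lead to $H'$, $\alpha'$ and $\psi'$. Then $H$ and $H'$ are isomorphic and non-zero in $\cT_K$, so by \eqref{eq.semi} there are non-zero maps in both directions between $H_0$ and $H'_0$. This forces $|\alpha-\alpha'|<1$, so $|\psi-\psi'|<2$. But $\psi-\psi'\in 2\Z$, so $\psi=\psi'$. We call this number $\psi(E)$, and (i) is clear.

If $\psi(E)>\psi(E')$, choose $\phi\in \Theta$ strictly between them. Then $E$ and $E'$ are isomorphic in $\cT_K$ to objects whose reductions lie in $P(>\phi)$ and $P(\leq \phi)$ respectively. So $\ext^0_K(E,E')=0$ by \eqref{eq.semi}, which proves (ii).
\end{proof}

\begin{thm}\label{thm.main}
Let $\cT$ be a K3 category which has a stability condition with enough objects. Then the central charge of every stability condition on $\cT$ lies in $\cP_0^+$, and
$$\Stab(\cT)\To \cP_0^+$$
is a covering map.
\end{thm}
\begin{proof}
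Suppose $\tau=(Z,P)$ has $Z\notin \cP_0^+$. By Proposition \ref{prop.P0}, $Z$ lies in the other component of $\cP$. So $Z$ and $Z_\sigma$ restrict to isomorphisms $\Lambda_\R\to \C$ which induce opposite orientations. This is an open condition, so we may assume that $\tau$ is rational.

Orient $\Lambda_\R$ using $Z_\sigma$, and take $v_0,\dots,v_k$ as in Lemma \ref{lem.lattice}. Choose $\sigma$-stable objects $F^i$ of class $v_i$, with $F^k=F^0[1]$. After applying even shifts we may assume that their $\sigma$-phases satisfy:
$$\phi_0<\phi_1<\dots<\phi_k=\phi_0+1.$$
Apply Proposition \ref{prop.deform} to $\Lambda$ and $F^0,\dots,F^{k-1}$. Call the resulting lifts $E^i\in \cT_R$, and set $E^k=E^0[1]$.

We have $0<\phi_{i+1}-\phi_i<1$. By stability and Serre duality, $\Ext^j(F^{i+1},F^i)$ vanishes unless $j$ is $1$ or $2$. The Euler characteristic is $-(v_i,v_{i+1})$, which is negative. So \eqref{eq.semi} shows that:
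$$\ext^1_K(E^{i+1},E^i)\neq 0.$$
By Lemma \ref{lem.phase}, the difference $\psi(E^{i+1})-\psi(E^i)$ is at most $1$. Since $Z$ reverses the orientation, this difference also lies in $(-1,0)+2\Z$. It is therefore negative, for every $i$. But these differences add up to $\psi(E^0[1])-\psi(E^0)=1$, which is a contradiction.

For the last statement, recall that for a 2-Calabi--Yau category the part of the stability manifold lying over $\cP_0$ is a covering space \cite[Proposition 8.3]{Br2}, \cite[Corollary 1.3]{Bay}. We have shown that all of $\Stab(\cT)$ lies over $\cP_0^+$.
\end{proof}

In particular $\cP^+$ does not depend on the choice of $\sigma$. It is intrinsic to the triangulated category $\cT$, and this gives the orientation conjecture.

\begin{cor}\label{cor.main}
Let $\cT$ and $\cT'$ be K3 categories, each having a stability condition with enough objects. Then every equivalence $\Phi:\cT\to \cT'$ carries $\cP^+(\cT)$ to $\cP^+(\cT')$.

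In particular, suppose each of $\cT$ and $\cT'$ is the derived category of a twisted K3 surface, or the Kuznetsov component of a cubic fourfold or of an even-dimensional Gushel--Mukai variety. Then the Hodge isometry of Mukai lattices induced by any Fourier--Mukai equivalence $\cT\to\cT'$ preserves the natural orientation of the positive four-spaces.
\end{cor}
\begin{proof}
The equivalence takes $\sigma$ to a stability condition on $\cT'$, whose central charge lies in $\cP^+(\cT')$ by Theorem \ref{thm.main}. This proves the first statement.

The natural orientation of the Mukai lattice is the sum of two orientations. One is the orientation that $\cP^+$ gives to a positive plane in $N_\R$. The other is given by the basis $\operatorname{Re}\Omega,\operatorname{Im}\Omega$ of the period plane, where $\Omega$ spans the $(2,0)$-part. We have just seen that the first is preserved. The second is preserved by any Hodge isometry, since rescaling $\Omega$ by a complex number does not change it.
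\end{proof}

\begin{rem}
Both applications of Proposition \ref{prop.pieces} work because $\Lambda$ can be chosen with no reference to $\tau$. We never ask the central charge of $\tau$ to survive the deformation as a class in $N\otimes \C$, we only restrict it to $\Lambda$. This is how the argument reaches components of $\Stab(\cT)$ about which nothing is known in advance.
\end{rem}

\begin{thebibliography}{BLMNPS}

\bibitem[AP]{AP} D. Abramovich and A. Polishchuk, \emph{Sheaves of t-structures and valuative criteria for stable complexes}, J. Reine Angew. Math. 590 (2006).

\bibitem[AT]{AT} N. Addington and R. Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math. J. 163 (2014).

\bibitem[Bay]{Bay} A. Bayer, \emph{A short proof of the deformation property of Bridgeland stability conditions}, Math. Ann. 375 (2019).

\bibitem[BB]{BB} A. Bayer and T. Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017).

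\bibitem[BLMNPS]{BLMNPS} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry and P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).

\bibitem[BLMS]{BLMS} A. Bayer, M. Lahoz, E. Macr\`i and P. Stellari, \emph{Stability conditions on Kuznetsov components}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem[BM]{BM} A. Bayer and E. Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. 198 (2014).

\bibitem[Br1]{Br1} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).

\bibitem[Br2]{Br2} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[GJ]{GJ} E. Getzler and J. D. S. Jones, \emph{$A_\infty$-algebras and the cyclic bar complex}, Illinois J. Math. 34 (1990).

\bibitem[Goo]{Goo} T. Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology 24 (1985).

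\bibitem[Huy]{Huy} D. Huybrechts, \emph{The K3 category of a cubic fourfold}, Compos. Math. 153 (2017).

\bibitem[HMS1]{HMS1} D. Huybrechts, E. Macr\`i and P. Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. 144 (2008).

\bibitem[HMS2]{HMS2} D. Huybrechts, E. Macr\`i and P. Stellari, \emph{Derived equivalences of K3 surfaces and orientation}, Duke Math. J. 149 (2009).

\bibitem[Kuz]{Kuz} A. Kuznetsov, \emph{Calabi--Yau and fractional Calabi--Yau categories}, J. Reine Angew. Math. 753 (2019).

\bibitem[KP]{KP} A. Kuznetsov and A. Perry, \emph{Derived categories of Gushel--Mukai varieties}, Compos. Math. 154 (2018).

\bibitem[Lan]{Lan} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem[LV]{LV} W. Lowen and M. Van den Bergh, \emph{The curvature problem for formal and infinitesimal deformations}, arXiv:1505.03698.

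\bibitem[MS]{MS} E. Macr\`i and P. Stellari, \emph{Lectures on non-commutative K3 surfaces, Bridgeland stability, and moduli spaces}, in Birational Geometry of Hypersurfaces, Springer (2019).

\bibitem[Muk]{Muk} S. Mukai, \emph{On the moduli space of bundles on K3 surfaces, I}, in Vector Bundles on Algebraic Varieties (Bombay, 1984), Tata Institute (1987).

\bibitem[PPZ]{PPZ} A. Perry, L. Pertusi and X. Zhao, \emph{Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties}, Geom. Topol. 26 (2022).

\bibitem[Pos]{Pos} L. Positselski, \emph{Weakly curved $A_\infty$-algebras over a topological local ring}, M\'em. Soc. Math. Fr. 159 (2018).

\bibitem[Pri]{Pri} J. P. Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma 12 (2024).

\bibitem[Rei]{Rei} E. Reinecke, \emph{Autoequivalences of twisted K3 surfaces}, Compos. Math. 155 (2019).

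\bibitem[Sze]{Sze} B. Szendr\H{o}i, \emph{Diffeomorphisms and families of Fourier--Mukai transforms in mirror symmetry}, in Applications of Algebraic Geometry to Coding Theory, Physics and Computation, Kluwer (2001).

\bibitem[Wei]{Wei} C. Weibel, \emph{The Hodge filtration and cyclic homology}, K-Theory 12 (1997).

\end{thebibliography}

\end{document}
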